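\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Equivariant Schr\"odinger maps]{Equivariant Schr\"odinger maps: bubbling and\\scattering beyond the hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $m$-equivariant Schr\"odinger maps from the plane to the sphere. Bejenaru, Ionescu, Kenig, and Tataru proved scattering for energies below $4\pi$, where the map stays in a hemisphere and their virial density has a sign. We show that, at any energy, a solution that does not scatter converges to a harmonic map along a sequence of times, after rescaling. In particular, solutions of degree zero with energy less than $8\pi m$ are global and scatter. This threshold is sharp for spacetime bounds.
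\end{abstract}

\maketitle

\section{Introduction}

We consider the Schr\"odinger map equation in two space dimensions:
\begin{equation}\label{sm}
\partial_t u = u\times\Delta u,\qquad u:I\times\R^2\to\mathbb S^2\subset\R^3.
\end{equation}
Both this flow and its scaling symmetry $u\mapsto u(\lambda^2t,\lambda x)$ preserve the energy
\[
E(u)=\tfrac12\int_{\R^2}|\nabla u|^2\,dx.
\]

Fix an integer $m\geq1$ and let $\mathsf R_\alpha$ denote rotation through the angle $\alpha$ about $\kk=(0,0,1)$. Throughout, solutions to \eqref{sm} are \emph{$m$-equivariant}, that is, $u(t,r,\theta)=\mathsf R_{m\theta}u(t,r,0)$, and \emph{smooth}, in the sense that $\nabla u\in C(I;H^j)$ for every $j$. Such solutions exist locally, are unique, and may be continued as long as all of these norms remain bounded; see \cite{DW,McG,SSB}. Equivariance forces $u(t,0)=\pm\kk$, and by symmetry we may assume $u(t,0)=\kk$. As $r\to\infty$, the map tends either to $\kk$ (degree zero) or to $-\kk$ (degree $m$).

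Our subject is the fate of large solutions. We say that $u$ \emph{scatters} forward in time if it exists on $[0,\infty)$ and $\nabla u\in L^4([0,\infty)\times\R^2)$. In this case $\nabla u$, written in a suitable frame, is asymptotic in $L^2$ to a free Schr\"odinger wave; see Section~\ref{S:2}. Solutions of small energy scatter \cite{BIKT1,CSU}. The harmonic maps $\mathsf R_\alpha Q(\lambda x)$, where
\[
Q(x)=\frac{(2\Re z,\,2\Im z,\,1-|z|^2)}{1+|z|^2}\qtq{and} z=(x_1+ix_2)^m,
\]
do not; they are stationary and have energy $4\pi m$. The dynamics near $Q$ is rich \cite{BT,GNT} and, when $m=1$, includes finite-time blowup \cite{MRR,P}.

One expects harmonic maps to be the only obstruction to scattering. For equivariant wave maps, Struwe \cite{St} showed that blowup always produces a harmonic map, and maps of degree zero are known to scatter below twice its energy; see \cite{CKLS}. The factor of two comes from the elementary bound $E(u)\geq2\pi m\int_0^\infty|\partial_ru_3|\,dr$, which in degree zero gives
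\begin{equation}\label{bog}
\inf u_3\geq 1-\tfrac{E(u)}{4\pi m}.
\end{equation}
Thus energy $8\pi m$ is needed to reach the south pole and return.

For \eqref{sm}, the closest result known to us is that of Bejenaru, Ionescu, Kenig, and Tataru \cite{BIKT2}, who proved scattering for equivariant maps of energy less than $4\pi$. They follow the scheme of \cite{KM} and conclude with a virial identity whose density has a definite sign when the map lies in a hemisphere. By \eqref{bog}, the energy guarantees this only up to half of the expected threshold. The radial case $m=0$, in which there are no nonconstant harmonic maps, was treated by Gustafson and Koo \cite{GK}.

We prove that harmonic maps are indeed the only obstruction, with no restriction on the energy or the degree:

\begin{theorem}\label{T}
Let $u_n$ be solutions to \eqref{sm} on compact intervals $I_n$ with
\[
\sup_nE(u_n)<\infty\qtq{and}\|\nabla u_n\|_{L^4(I_n\times\R^2)}\to\infty.
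\]
After passing to a subsequence, there are $t_n\in I_n$, $\lambda_n>0$, and $\alpha\in\R$ so that
\[
u_n(t_n,\lambda_n\,\cdot)\to\mathsf R_\alpha Q\ \text{ in }H^1_{\rm loc}(\R^2)\qtq{and}\lambda_n^{-2}\operatorname{dist}(t_n,\partial I_n)\to\infty.
\]
\end{theorem}

From this we deduce the analogues of both wave map results:

\begin{theorem}\label{T2}
{\upshape(a)} Let $u$ be a solution to \eqref{sm} with maximal forward lifespan $[0,T_+)$. Either $u$ scatters, or there are $t_n\to T_+$, $\lambda_n>0$, and $\alpha\in\R$ so that $u(t_n,\lambda_n\,\cdot)\to\mathsf R_\alpha Q$ in $H^1_{\rm loc}(\R^2)$. Here $\lambda_n^2=o(T_+-t_n)$ if $T_+<\infty$, and $\lambda_n^2=o(t_n)$ otherwise.\\
{\upshape(b)} Every solution of degree zero with $E(u)\leq E_0<8\pi m$ is global, scatters in both time directions, and obeys
\begin{equation}\label{STB}
\|\nabla u\|_{L^4(\R\times\R^2)}\leq C(m,E_0).
\end{equation}
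{\upshape(c)} The best constant in \eqref{STB} diverges as $E_0\uparrow8\pi m$.
\end{theorem}

Let us describe the proof. We use a virial identity one derivative above that of \cite{BIKT2}. Formally, every equivariant solution satisfies
\begin{equation}\label{virial}
\tfrac{d^2\ }{dt^2}\int|x|^2|\nabla u|^2\,dx=8\int|\partial_tu|^2\,dx+2W(u),
\end{equation}
where
\[
W(u)=\int\bigl(|\partial_1u|^2-|\partial_2u|^2\bigr)^2+4(\partial_1u\cdot\partial_2u)^2\,dx.
\]
When $m=0$, the favorable sign in \eqref{virial} was exploited in \cite{GK}. We will discard the first term on the right and keep $W$, whose time integral depends continuously on the data in the energy topology. However, $W$ vanishes on many maps that are not harmonic. For example, one may fold $Q$ along a circle, taking $Q(x)$ for $|x|\leq\rho$ and $Q(\rho^2x/|x|^2)$ for $|x|\geq\rho$. These maps have degree zero and realize every energy in $(0,8\pi m)$.

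Here we borrow the central idea of Killip, Murphy, and Visan \cite{KMV}. In their study of the cubic-quintic NLS, they also faced a nonnegative virial that vanishes at states other than solitons. They noticed that no trajectory can remain among these states, and turned this into a lower bound for the virial integrated over intervals of fixed size. This is phase one of our argument. In our setting, it is local smoothing that prevents a fold from persisting.

Phase two is the competing upper bound. The difficulty is that the virial action is not controlled by the energy and there is no conservation law at higher regularity. We bound the action of a minimal counterexample by a maximal function of its scattering norm, and then choose the endpoints of the time interval where this maximal function is small.

\section{Preliminaries}\label{S:2}

Implicit constants may depend on $m$ and on the energy. Following \cite{BIKT2,CSU}, we first recast \eqref{sm} as a mass-critical system. Let $\cH\subset L^2(\R^2;\C^2)$ consist of the pairs $\Psi=(\Psi^+,\Psi^-)$ of the form $\Psi^\pm=e^{i(m\pm1)\theta}\psi^\pm(r)$. Given $\Psi\in\cH$, define $p$, $w$, and $c$ by
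\[
\psi^\pm=p\mp w\qtq{and}c(r)=m-\int_0^r\Re(p\bar w)\,s\,ds.
\]
The system in question is
\begin{equation}\label{sys}
(i\partial_t+\Delta)\Psi^\pm=V^\pm\Psi^\pm,\quad V^\pm=-\tfrac12|\psi^\pm|^2\mp\tfrac{2(m-c)}{r^2}+\int_r^\infty\Re\bigl(\psi^+\overline{\psi^-}\bigr)\tfrac{ds}s.
\end{equation}

We call $\Psi\in\cH$ \emph{compatible} if
\begin{equation}\label{comp}
\partial_r(rw)=cp\quad\text{on }(0,\infty).
\end{equation}
This property survives limits in $L^2_{\rm loc}(\R^2)$. It implies that $w\in H^1_{\rm loc}((0,\infty))$ and that $|rw|^2+c^2$ is constant. As $c$ has limits at $0$ and $\infty$, while $rw\in L^2(dr/r)$, it follows that
\begin{equation}\label{sphere}
|rw|^2+c^2=m^2\qtq{and}c(\infty)=\pm m.
\end{equation}

\begin{lemma}\label{L:gauge}
Let $u$ solve \eqref{sm}. There is a unit vector field $e\perp u$ so that, writing $\phi_a=\partial_au\cdot(e+iu\times e)$, the pair $\Psi^\pm=\phi_1\pm i\phi_2$ is a compatible solution to \eqref{sys}. Moreover,
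\[
|\Psi|^2=2|\nabla u|^2,\qquad c=mu_3,\qquad W(u)=\int|\Psi^+\Psi^-|^2\,dx,
\]
and $\Psi$ is bounded in every $H^j$ on a time interval if and only if $\nabla u$ is.
\end{lemma}

\begin{proof}
Define $e$ by parallel transport of $(1,0,0)$ along rays from the origin. Put $A_a=\partial_ae\cdot(u\times e)$ and $D_a=\partial_a+iA_a$. Then $A_r=0$,
\begin{equation}\label{struct}
D_a\phi_b=D_b\phi_a,\qtq{and}\partial_aA_b-\partial_bA_a=\Im(\phi_a\bar\phi_b).
\end{equation}
By equivariance, $\phi_r=e^{im\theta}p$, $\phi_\theta=ire^{im\theta}w$, and $\phi_t=ie^{im\theta}\tau$ with $p,w,\tau$ radial, while $A_\theta=m(u_3-1)$. Taking $(a,b)=(r,\theta)$ in \eqref{struct} gives $mu_3=c$ and \eqref{comp}. Equation \eqref{sm} now reads
\begin{equation}\label{tau}
\tau=p_r+\tfrac1rp-\tfrac crw=\bigl(\partial_r+\tfrac{1\pm c}r\bigr)\psi^\pm,
\end{equation}
where the second equality uses \eqref{comp}.

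Let $H=\frac12(|p|^2-|w|^2)=\frac12\Re(\psi^+\overline{\psi^-})$. By \eqref{struct} and \eqref{comp}, we have $\partial_rA_t=-\Re(\bar p\tau)=-H_r-\frac2rH$. Rotating the frame through an angle that depends only on $t$, we arrange that $A_t=-H+2\int_r^\infty H\,\frac{ds}s$. Finally, \eqref{struct} gives $D_tp=i\tau_r$ and $D_tw=\frac{ic}r\tau$, whence
\[
-iD_t\psi^\pm=\bigl(\partial_r\mp\tfrac cr\bigr)\tau=\Bigl(\partial_r^2+\tfrac1r\partial_r-\tfrac{(1\pm c)^2}{r^2}\mp\Re(p\bar w)\Bigr)\psi^\pm.
\]
This is \eqref{sys}, because \eqref{sphere} yields
\begin{equation}\label{c2}
(1\pm c)^2=(m\pm1)^2-r^2|w|^2\mp2(m-c).
\end{equation}

The formulas for $|\Psi|^2$ and $W$ are immediate. For the last claim, note that $(A_1,A_2)$ is the Biot--Savart field of $\frac14(|\Psi^+|^2-|\Psi^-|^2)$. If the derivatives of $\Psi$ up to order $j$ lie in $L^2\cap L^\infty$, then those of $(A_1,A_2)$ are bounded, and so $u$ and $e$ have bounded derivatives up to order $j+1$. Both implications follow by induction.
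\end{proof}

A solution to \eqref{sys} will mean a function in $C(I;\cH)\cap L^4_{t,\rm loc}L^4_x$ obeying the Duhamel formula. We write $F(\Psi)=(V^+\Psi^+,V^-\Psi^-)$,
\[
M(\Psi)=\|\Psi\|_{L^2}^2,\qtq{and}S_I(\Psi)=\int_I\int_{\R^2}|\Psi|^4\,dx\,dt.
\]
A \emph{rescaling} of $\Psi$ is a solution of the form $\lambda\Psi(t_0+\lambda^2t,\lambda x)$.

\begin{proposition}[Local theory]\label{P:LT}\leavevmode\\
{\upshape(i)} Each datum in $\cH$, prescribed at a finite time or as a scattering state, launches a unique maximal solution. The norms $\|\Psi^\pm\|_{L^2}$ are conserved. If $S$ is finite up to an endpoint of the lifespan, then this endpoint is infinite and $e^{-it\Delta}\Psi(t)$ converges there in $L^2$. If $S_I(e^{it\Delta}\Psi(0))$ is small and $0\in I$, then $\Psi$ exists on $I$ and $S_I(\Psi)\lesssim S_I(e^{it\Delta}\Psi(0))\lesssim M(\Psi)^2$.\\
{\upshape(ii)} Given $K,\eps>0$ there is $\delta>0$ with the following property. If $t_0\in I$, $S_I(\tilde\Psi)\leq K$, and
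\[
\|\Psi(t_0)-\tilde\Psi(t_0)\|_{L^2}+\|(i\partial_t+\Delta)\tilde\Psi-F(\tilde\Psi)\|_{L^{4/3}(I\times\R^2)}\leq\delta,
\]
then the solution $\Psi$ exists on $I$ and $\|\Psi-\tilde\Psi\|_{L^\infty_tL^2_x\cap L^4_{t,x}}\leq\eps$.\\
{\upshape(iii)} If $S_I(\Psi)\leq K$, $t_0\in I$, and $s\geq0$, then
\[
\|\Psi\|_{L^\infty_tH^s_x}\lesssim_{K,s}\|\Psi(t_0)\|_{H^s}\qtq{and}\bigl\||x|^{1/2}\Psi\bigr\|_{L^4_tL^\infty_x}\lesssim_K\|\Psi(t_0)\|_{L^2}.
\]
The second estimate also holds for free waves in $\cH$, with $I=\R$.\\
{\upshape(iv)} On a compact interval, a family of solutions with $M$ and $S$ bounded is bounded in $L^2_tH^{1/2}_{\rm loc}$ and precompact in $L^2_tL^2_{\rm loc}$. Within such a family, convergence of the data in $L^2$ implies convergence in $L^2_tH^{1/2}_{\rm loc}$.
\end{proposition}

\begin{proof}
Let $\mathsf Hh(x)=\int_0^1h(\sigma x)\sigma\,d\sigma$ and let $\mathsf B$ be the Fourier multiplier with symbol $(\xi_1-i\xi_2)/(\xi_1+i\xi_2)$. Both are bounded on $\dot H^s$ for $s\geq0$ and commute with dilations. For radial $h$ we have $\mathsf B(e^{2i\theta}h)=h-2\int_r^\infty h\,\frac{ds}s$, as one sees by applying $\partial_1+i\partial_2$. Hence $\mathsf{HB}(e^{2i\theta}h)=-\int_r^\infty h\,\frac{ds}s$, and so
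\begin{equation}\label{Vform}
V^\pm=-\tfrac12|\Psi^\pm|^2+\mathsf H\Bigl[\pm\tfrac12\bigl(|\Psi^+|^2-|\Psi^-|^2\bigr)-\Re\mathsf B\bigl(\Psi^+\overline{\Psi^-}\bigr)\Bigr].
\end{equation}
Thus $F$ comes from a bounded real-trilinear map $(L^4)^3\to L^{4/3}$, and the fractional product rule gives $\||\nabla|^sF(\Psi)\|_{L^{4/3}}\lesssim\|\Psi\|_{L^4}^2\||\nabla|^s\Psi\|_{L^4}$. As $V^\pm$ are real, parts (i), (ii), and the first estimate in (iii) follow from the Strichartz inequality exactly as for the cubic NLS; see \cite{TVZ}.

The weighted estimate is proved as in \cite{KTV}. On angular momentum $k$, the kernel of $e^{it\Delta}$ has modulus $C|t|^{-1}|J_k(rr'/2t)|\lesssim|trr'|^{-1/2}$. The bound for free waves then follows from $TT^*$ and the Hardy--Littlewood--Sobolev inequality. The Christ--Kiselev lemma \cite{CK} extends both this and the local smoothing estimate \cite{CS} to forcing terms in $L^{4/3}_{t,x}$. Precompactness follows from the Aubin--Lions lemma.
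\end{proof}

The next result is the profile decomposition of \cite{BV,MV}. Translations and boosts are absent for the same reason as in the radial case \cite[\S7]{TVZ}: rotations act on each component of $\cH$ by a phase, so a profile with a divergent translation or boost would have arbitrarily many orthogonal copies.

\begin{proposition}[Profile decomposition]\label{P:PD}
Along a subsequence, any bounded sequence in $\cH$ may be written, for each $J$, as
\[
f_n(x)=\sum_{j=1}^J\tfrac1{\lambda_n^j}\bigl[e^{it_n^j\Delta}f^j\bigr]\bigl(\tfrac x{\lambda_n^j}\bigr)+\omega_n^J(x),
\]
where $f^j\in\cH$ may vanish and either $t_n^j\equiv0$ or $t_n^j\to\pm\infty$. Moreover,
\begin{gather*}
\lim_{J\to\infty}\limsup_{n\to\infty}S_\R(e^{it\Delta}\omega_n^J)=0,\qquad M(f_n)-\sum_{j=1}^JM(f^j)-M(\omega_n^J)\to0,\\
\frac{\lambda_n^j}{\lambda_n^k}+\frac{\lambda_n^k}{\lambda_n^j}+\frac{|t_n^j(\lambda_n^j)^2-t_n^k(\lambda_n^k)^2|}{\lambda_n^j\lambda_n^k}\to\infty\qu\text{for }j\neq k.
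\end{gather*}
\end{proposition}

We now give the localized form of \eqref{virial}.

\begin{proposition}[The localized virial inequality]\label{P:LV}
Let $\Psi$ be a solution to \eqref{sys} that is compatible throughout $[t_1,t_2]$, with $\Psi(t_1)\in H^{2/3}$. For every $R>0$,
\begin{equation}\label{LV}
\int_{t_1}^{t_2}\!\!\int_{|x|\leq R}|\Psi^+\Psi^-|^2\leq C_0R\sum_{i=1}^2\|\Psi(t_i)\|_{\dot H^{1/2}}^2+C_0\int_{t_1}^{t_2}\!\!\int_{|x|\geq R}|\Psi|^4+\frac{|\Psi|^2}{|x|^2},
\end{equation}
where $C_0$ depends only on $m$.
\end{proposition}

\begin{proof}
Let $a(r)=Rb(r/R)$, where $b$ is smooth, $0\leq b'\leq1$, $b(\rho)=\rho$ for $\rho\leq1$, and $b$ is constant for $\rho\geq2$. Write $\psi=\psi^+$ and
\[
Y(t)=\int a(|x|)\tfrac x{|x|}\cdot\Im\bigl(\overline{\Psi^+}\nabla\Psi^+\bigr)\,dx.
\]
Functions of angular momentum $m+1$ obey Hardy's inequality. On such functions, multiplication by $a\,x/|x|$ therefore has norm $O(R)$ in $\dot H^1$ as well as in $L^2$. By interpolation, $|Y|\lesssim R\|\Psi\|_{\dot H^{1/2}}^2$.

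For $H^\infty$ solutions to \eqref{sys}, compatible or not, the usual Morawetz identity reads
\[
Y'=\int2a'|\psi_r|^2+2(m+1)^2\tfrac a{r^3}|\psi|^2-\tfrac12\Delta\bigl(a'+\tfrac ar\bigr)|\psi|^2-a\,\partial_rV^+|\psi|^2\,dx.
\]
By \eqref{sys}, the last term contributes
\[
\int\tfrac ar\Gamma|\psi|^2-\tfrac14\bigl(a'+\tfrac ar\bigr)|\psi|^4\,dx,\qtq{where}\Gamma=2\Re(p\bar w)-\tfrac{4(m-c)}{r^2}+|p|^2-|w|^2.
\]
Note that $\Psi\mapsto\Gamma$ is continuous from $L^4$ to $L^2$.

Apply this to the solutions whose data at $t_1$ are frequency truncations of $\Psi(t_1)$. By Proposition~\ref{P:LT}, they are bounded in $L^\infty_tH^{2/3}$ and converge to $\Psi$ in $C_tH^{1/2}\cap L^4_{t,x}$. The first two terms in $Y'$ are nonnegative and lower semicontinuous, and all the others converge. As $R$ is arbitrary, we learn that $\Psi^+\in L^2_tH^1_{\rm loc}(\R^2)$. Now $a/r=a'=1$ for $r\leq R$, while $|\Gamma|\lesssim|\Psi|^2+r^{-2}$ by \eqref{sphere}. Therefore
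\begin{equation}\label{LV2}
Y(t_2)-Y(t_1)\geq\int_{t_1}^{t_2}\!\!\int a'\mathcal D-C\int_{t_1}^{t_2}\!\!\int_{|x|\geq R}|\Psi|^4+\frac{|\Psi|^2}{|x|^2},
\end{equation}
where $\mathcal D=2|\psi_r|^2+\frac{2(m+1)^2}{r^2}|\psi|^2+\Gamma|\psi|^2-\frac12|\psi|^4$.

The sign of $\mathcal D$ comes from compatibility. Using \eqref{c2}, then $|p|^2+|w|^2=\frac12(|\psi^+|^2+|\psi^-|^2)$ and $c_r=-r\Re(p\bar w)$, we find
\begin{align*}
\mathcal D&=2|\psi_r|^2+\tfrac{2(1+c)^2}{r^2}|\psi|^2+2\Re(p\bar w)|\psi|^2+\bigl(|p|^2+|w|^2-\tfrac12|\psi|^2\bigr)|\psi|^2\\
&=2\bigl|\psi_r+\tfrac{1+c}r\psi\bigr|^2+\tfrac12|\psi^+\psi^-|^2-\tfrac2r\partial_r\bigl[(1+c)|\psi|^2\bigr].
\end{align*}
We integrate the last term by parts. There is no boundary term at the origin because $\psi_r$ and $\psi/r$ are locally square integrable. The result is $2\int\frac{a''}r(1+c)|\psi|^2\,dx$, which may be absorbed into the error in \eqref{LV2}. This proves \eqref{LV}.
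\end{proof}

\section{Proofs of Theorems~\ref{T} and~\ref{T2}}

Let $u_n$ be as in Theorem~\ref{T}, and let $\Psi[u_n]$ be the solutions on $I_n$ provided by Lemma~\ref{L:gauge}. In the spirit of \cite{DKM}, we look for a minimal counterexample among their limits.

\begin{definition}
A solution $\Psi$ to \eqref{sys} on an open interval $I$ belongs to $\cL$ if it is the limit in $L^2_{\rm loc}(I\times\R^2)$ of rescalings of members of $\{\Psi[u_n]\}$, whose time intervals eventually contain each compact subset of $I$. We set
\[
M_c=\inf\Bigl\{M:\ \sup\{S_I(\Psi):\Psi\in\cL,\ M(\Psi)\leq M\}=\infty\Bigr\}.
\]
We call $\Psi$ \emph{critical} if it is maximal, belongs to $\cL$, has mass $M_c$, and has $S$ infinite in both time directions.
\end{definition}

The class $\cL$ is closed under rescaling, under restriction in time, and, by diagonalization, under limits of the type just described. Its members are compatible at almost every time and so, by continuity, at every time. By hypothesis and the small data theory, $0<M_c<\infty$. Our goal is to find a global critical solution with $\Psi^+\equiv0$.

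\begin{proposition}[Palais--Smale condition]\label{P:PS}
Let $\Psi_n\in\cL$ be defined on intervals $J_n\ni0$. Suppose that $\limsup M(\Psi_n)\leq M_c$ and that $S(\Psi_n)\to\infty$ on both $J_n\cap(-\infty,0]$ and $J_n\cap[0,\infty)$. Then, modulo dilations, a subsequence of $\Psi_n(0)$ converges in $L^2$ to the initial datum of a critical solution.
\end{proposition}

\begin{proof}
We follow \cite{KV}. Apply Proposition~\ref{P:PD} to $\Psi_n(0)$ and let $t^j=\lim_nt^j_n$. Let $U^j$ be the maximal solution that agrees asymptotically with $e^{it\Delta}f^j$ as $t\to t^j$, let $T^j$ be the right endpoint of its lifespan, and put
\[
U^j_n(t,x)=\tfrac1{\lambda^j_n}U^j\bigl(t^j_n+\tfrac t{(\lambda_n^j)^2},\tfrac x{\lambda^j_n}\bigr).
\]
For large $j$ we have $S_\R(U^j)\lesssim M(f^j)^2$.

Suppose $T_n\in(0,\infty]$ are such that $\limsup_nS_{[0,T_n)}(U_n^j)<\infty$ for each $j$. Then
\begin{equation}\label{approx}
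\begin{gathered}
\limsup_{n\to\infty}S_{[0,T_n)}(\Psi_n)<\infty,\\
\lim_{J\to\infty}\limsup_{n\to\infty}S_{[0,T_n)}\Bigl(\Psi_n-\sum_{j\leq J}U^j_n\Bigr)=0,
\end{gathered}
\end{equation}
where $\Psi_n$ is continued past $J_n$ if necessary. This follows in the usual way by applying Proposition~\ref{P:LT}(ii) to $\sum_{j\leq J}U^j_n+e^{it\Delta}\omega^J_n$, once we check that the nonlocal terms decouple. By \eqref{Vform}, the cross terms have the form $\mathsf T(U^i_n\overline{U^j_n})U^k_n$, with $\mathsf T$ bounded on $L^2$ and commuting with dilations. If $i\neq j$, then $U^i_n\overline{U^j_n}\to0$ in $L^2_{t,x}$. If $i=j\neq k$, then the first factor is a rescaling of a fixed $L^2_{t,x}$ function, with parameters orthogonal to those of $U_n^k$. In either case, the product tends to zero in $L^{4/3}_{t,x}$.

Call $j$ \emph{bad} if $t^j\neq+\infty$ and $S_{(t^j,T^j)}(U^j)=\infty$. There are finitely many bad indices, and at least one, for otherwise we could take $T_n=\infty$ in \eqref{approx}. For bad $j$ and $K\in\mathbb N$, define $b^j_K$ by $S_{(t^j,b^j_K)}(U^j)=K$, and let
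\[
T_n(K)=\min_{j\text{ bad}}\,(\lambda_n^j)^2(b^j_K-t^j_n).
\]
After passing to a subsequence and relabeling, there are infinitely many $K$ for which $j=1$ attains this minimum for all large $n$.

For such $K$, \eqref{approx} holds with $T_n=T_n(K)$; in particular, $T_n(K)\in J_n$ for large $n$. Rescale $\Psi_n$ using the parameters of the first profile. The other profiles tend weakly to zero, so the rescaled solutions converge weakly to $U^1$ on compact subsets of $(t^1,b^1_K)$. By Proposition~\ref{P:LT}(iv), they converge in $L^2_{\rm loc}$. Thus the restriction of $U^1$ to $(t^1,T^1)$ belongs to $\cL$.

It follows that $M(f^1)\geq M_c$. Hence there are no other profiles and $\omega_n^1\to0$ in $L^2$. If $t^1=-\infty$, then Proposition~\ref{P:LT}(i) would bound $S_{(-\infty,0]}(\Psi_n)$. So $t^1=0$ and the dilated data converge to $U^1(0)$. By stability, $S(U^1)$ is infinite in both time directions, and the rescaled $\Psi_n$ converge to $U^1$, with $S$ bounded, on each compact subinterval of its lifespan. Such a subinterval must eventually lie in the rescaled $J_n$. Therefore $U^1$ is critical.
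\end{proof}

By the definition of $M_c$, sequences as in Proposition~\ref{P:PS} exist, and hence so do critical solutions. We call $J$ a \emph{unit interval} for such a solution if $S_J(\Psi)=1$, and define $\ell(t)$ by requiring that $[t,t+\ell(t)]$ be a unit interval. This length depends continuously on $t$ and on the initial datum. Proposition~\ref{P:PS} therefore shows that
\[
\mathcal K=\{\Psi(0):\Psi\text{ is critical and }\ell(0)=1\}
\]
is compact in $L^2$. By stability, the corresponding solutions form a compact subset of $L^4([0,1]\times\R^2)$. After rescaling, we deduce that adjacent unit intervals have comparable lengths and that
\begin{equation}\label{tight}
\int_{|x|\geq L\sqrt{\ell(t)}}|\Psi(t)|^2\,dx+\int_t^{t+\ell(t)}\!\!\int_{|x|\geq L\sqrt{\ell(t)}}|\Psi|^4+\frac{|\Psi|^2}{|x|^2}\longrightarrow0
\end{equation}
as $L\to\infty$, uniformly over all critical solutions and all times.

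Blowup in finite time is excluded using the local conservation law for $u_3$, much as in \cite{BIKT2,KM}.

\begin{lemma}\label{L:global}
Every critical solution is global.
\end{lemma}

\begin{proof}
For smooth solutions to \eqref{sys}, local conservation of mass gives $c_t=r\Im(\bar pw_r+\bar wp_r)$. Hence, for $\chi\in C^\infty_c((0,\infty))$,
\[
\tfrac{d\ }{dt}\int\chi c\,r\,dr=\int2\chi r^2\Im(\bar pw_r)-(\chi r^2)'\Im(\bar wp)\,dr.
\]
By Proposition~\ref{P:LT}(iv), this extends to all solutions, with the first term read as an $H^{1/2}\times H^{-1/2}$ pairing. For compatible solutions $rw_r=cp-w$, and so
\begin{equation}\label{mag}
\tfrac{d\ }{dt}\int\chi c\,r\,dr=-\int\chi'\,\Im(r\bar wp)\,r\,dr.
\end{equation}
As $\bar wp\in L^1(r\,dr)$, we may also allow $\chi$ to be constant near the origin.

Let $\Psi$ be critical and put $\nu=|c-c(\infty)|$. Note that $c(\infty)$ is conserved, because $\|\Psi^\pm\|_{L^2}$ are, and that $|rw|^2\leq2m\nu$ by \eqref{sphere}. Given a smooth cutoff $\zeta$ equal to $1$ near zero, \eqref{mag} shows that $y_R(t)=\int\zeta(r/R)^2\nu\,r\,dr$ obeys $|y_R'|\lesssim R^{-1}\sqrt{y_R}$.

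If the lifespan has a finite endpoint $T$, then $\ell(t)\to0$ as $t\to T$. Since $\nu(t,r)\lesssim\int_{|x|>r}|\Psi(t)|^2\,dx$, \eqref{tight} gives $y_R(t)\to0$ as $t\to T$. Thus $y_R(t)\lesssim|T-t|^2R^{-2}$, and sending $R\to\infty$ yields $\nu\equiv0$. But then $w\equiv0$ by \eqref{sphere} and $p\equiv0$ by \eqref{comp}, contradicting $M_c>0$.
\end{proof}

We come to phase one, which is modeled on \cite[Lemma~3.3]{KMV}.

\begin{lemma}\label{L:one}
Let $\Psi$ be a compatible solution on $[0,1]$ with $\int_0^1\!\int|\Psi^+\Psi^-|^2\,dx\,dt=0$. Then $\Psi^+\equiv0$.
\end{lemma}

\begin{proof}
By local smoothing, there is a time at which $\psi^+\psi^-=0$ almost everywhere and $\psi^\pm\in H^{1/2}_{\rm loc}((0,\infty))$. As $\|\Psi^+\|_{L^2}$ is conserved, it suffices to work at this time. If $w\equiv0$, then $\Psi=0$ by \eqref{comp} and \eqref{sphere}.

Otherwise, let $\Lambda$ be a component of $\{r>0:w(r)\neq0\}$. The function $h=p/w$ belongs to $H^{1/2}_{\rm loc}(\Lambda)$ and takes only the values $\pm1$. We claim that it is constant. If not, pairing with a test function $\chi$ for which $\int h\chi'\neq0$ shows that, on a compact subinterval and for small $s$,
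\[
\|h(\cdot+s)-h\|_{L^2}^2=2\|h(\cdot+s)-h\|_{L^1}\gtrsim|s|.
\]
This makes the local $H^{1/2}$ seminorm diverge.

Thus $rc_r=-h(m^2-c^2)$ on $\Lambda$, with $h$ constant and $|c|<m$. By ODE uniqueness, $c$ cannot reach $\pm m$ at a point of $(0,\infty)$, so $\Lambda=(0,\infty)$. Finally, $c(0)=m$ forces $h=1$, that is, $\psi^+=0$.
\end{proof}

For phase two, we must control the boundary terms in \eqref{LV}. Given a global solution, define
\[
g(t)=\|\Psi(t)\|_{L^4}^4+\bigl\||x|^{1/2}\Psi(t)\bigr\|_{L^\infty}^4\qtq{and}G(t)=\sup_{h>0}\frac1{2h}\int_{t-h}^{t+h}g(t')\,dt'.
\]
The following is a scale-invariant form of the additional regularity theorem of \cite{KTV}. Its proof uses the double Duhamel argument of \cite{CKSTT}.

\begin{lemma}\label{L:reg}
Every critical solution obeys $\|\Psi(t)\|_{\dot H^s}\lesssim_sG(t)^{s/2}$ for $0<s<\frac34$.
\end{lemma}

\begin{proof}
We may take $t=0$ and assume that $G=G(0)$ is finite. As adjacent unit intervals have comparable lengths, $\ell(t)\lesssim|t|$ for large $|t|$. For Schwartz $f$ and $\eta>0$, the dispersive estimate and \eqref{tight} give
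\[
|\langle\Psi(t),e^{it\Delta}f\rangle|\leq\eta+C(\eta,f)\,|t|^{-1}\sqrt{\ell(t)}.
\]
Thus $e^{-it\Delta}\Psi(t)\rightharpoonup0$ as $t\to\pm\infty$. Writing $P$ for a smooth projection onto frequencies $|\xi|\geq N$, we obtain the weakly convergent representations
\[
P\Psi(0)=i\int_0^{\pm\infty}e^{-it\Delta}PF(\Psi(t))\,dt=X^\pm+Z^\pm.
\]
Here $Z^\pm$ is the contribution of the part of $F$ in the region $\{|t|\geq N^{-2},\ |x|\leq N|t|\}$, and $X^\pm$ is the rest. Expanding $\langle P\Psi(0)-X^+,P\Psi(0)-X^-\rangle$, we see that
\begin{equation}\label{DD}
\|P\Psi(0)\|_{L^2}^2\lesssim\|X^+\|_{L^2}^2+\|X^-\|_{L^2}^2+|\langle Z^+,Z^-\rangle|.
\end{equation}

By the Strichartz inequality, times $|t|\leq N^{-2}$ contribute $O((G/N^2)^{3/4})$ to $X^\pm$. Next, consider the region $T\leq|t|\leq2T$, $|x|>N|t|$. By \eqref{sys} and the inequalities of Minkowski and H\"older,
\[
\bigl\||x|^{1/2}V^\pm\bigr\|_{L^2}\lesssim\bigl\||x|^{1/4}\Psi\bigr\|_{L^4}^2\leq\bigl\||x|^{1/2}\Psi\bigr\|_{L^\infty}\|\Psi\|_{L^2}\lesssim g^{1/4}.
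\]
Likewise, $\||x|^{1/4}e^{it\Delta}f\|_{L^8_tL^4_x}\lesssim\|f\|_{L^2}$ for $f\in\cH$, by Proposition~\ref{P:LT}(iii). By duality, the contribution of this region to $X^\pm$ is therefore
\[
\lesssim(NT)^{-1}\bigl\|g^{3/8}\bigr\|_{L^{8/7}(\{|t|\leq2T\})}\lesssim N^{-1}G^{3/8}T^{-1/8}.
\]
Summing over dyadic $T\geq N^{-2}$ gives $O((G/N^2)^{3/8})$.

Finally, let $t'\leq-N^{-2}$ and $t\geq N^{-2}$. If $|x|\leq N|t|$ and $|y|\leq N|t'|$, then $|x-y|\leq N|t-t'|$. At such points, nonstationary phase shows that the kernel of $P^2e^{i(t-t')\Delta}$ is $O(N^2(N^2|t-t'|)^{-10})$. Since $\|F(\Psi(t))\|_{L^1}\lesssim g(t)^{1/2}$,
\[
|\langle Z^+,Z^-\rangle|\lesssim N^2\Bigl(\int_{|t|\geq N^{-2}}(N^2|t|)^{-5}g(t)^{1/2}\,dt\Bigr)^2\lesssim G/N^2.
\]

Returning to \eqref{DD}, we obtain $\|P\Psi(0)\|_{L^2}\lesssim(G/N^2)^{3/8}$ whenever $N^2\geq G$. Lower frequencies are controlled by the mass, and the lemma follows.
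\end{proof}

We can now play the two phases against each other.

\begin{proposition}\label{P:main}
There is a critical solution with $\Psi^+\equiv0$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{L:one} and the compactness of $\mathcal K$, there is $\kappa>0$ so that $\int_J\int|\Psi^+\Psi^-|^2\geq2\kappa$ for every unit interval $J$ of every critical solution. By \eqref{tight}, we may then fix $L$ so that $R\geq L|J|^{1/2}$ implies
\begin{equation}\label{unit}
\int_J\int_{|x|\leq R}|\Psi^+\Psi^-|^2\geq\kappa\qtq{and}C_0\int_J\int_{|x|\geq R}|\Psi|^4+\frac{|\Psi|^2}{|x|^2}\leq\frac\kappa2.
\end{equation}

We first select a convenient solution. For any critical solution and any $n$, there is a time $t_n$ so that $\ell(t)\geq\frac12\ell(t_n)$ whenever $|t-t_n|\leq n\ell(t_n)$. Otherwise, iteration would produce a convergent sequence of times along which $\ell\to0$, in violation of Lemma~\ref{L:global}. Rescaling about $t_n$ and taking a limit in $\mathcal K$, we obtain a critical solution $\Psi$ with $\ell\geq\frac12$ on all of $\R$. Writing $\Sigma(T)=S_{[-T,T]}(\Psi)$, we then have
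\[
\Sigma(T)\to\infty\ \text{ as }T\to\infty\qtq{and}\beta(T):=\sup_{T'\geq T}\frac{\Sigma(T')}{T'}<\infty.
\]

Let $T$ be large. Applying Proposition~\ref{P:LT}(iii) on each unit interval gives $\int_{-T'}^{T'}g\lesssim\Sigma(T')\leq T'\beta(T)$ for all $T'\geq T$. Hence, for $|t|\leq2T$, the averages with $h\geq T$ in the definition of $G(t)$ are $O(\beta(T))$. The remaining averages involve only the restriction of $g$ to $[-3T,3T]$. The weak-type maximal inequality thus provides times
\[
t_1\in[-2T,-T]\qtq{and}t_2\in[T,2T]\qtq{with}G(t_1)+G(t_2)\lesssim\beta(T).
\]
By Lemma~\ref{L:reg}, $\Psi(t_i)\in H^{2/3}$ and $\|\Psi(t_i)\|_{\dot H^{1/2}}^2\lesssim\beta(T)^{1/2}$.

Partition $\R$ into unit intervals. As adjacent ones have comparable lengths, those that meet $[t_1,t_2]$ have length $O(T)$. So \eqref{unit} applies to all of them with a single $R\lesssim L\sqrt T$. If $q$ of these intervals are contained in $[t_1,t_2]$, then at most $q+2$ meet it, and $q\geq\Sigma(T)-2$. Proposition~\ref{P:LV} now yields
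\[
\kappa q\leq CL\sqrt{T\beta(T)}+\tfrac\kappa2(q+2),\qtq{whence}\Sigma(T)\lesssim1+\sqrt{T\beta(T)},
\]
uniformly for large $T$.

Given a large $T_0$, choose $T\geq T_0$ with $\Sigma(T)/T\geq\frac12\beta(T_0)\geq\frac12\beta(T)$. Then $\Sigma(T)\lesssim1+\sqrt{\Sigma(T)}$, and so $\Sigma(T_0)\leq\Sigma(T)\lesssim1$. This contradicts the divergence of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T}]
Let $\Psi$ be as in Proposition~\ref{P:main}. It is global and belongs to $\cL$, so it is a limit of rescalings of the $\Psi[u_n]$ whose time intervals exhaust $\R$. No single $u_n$ can occur infinitely often here: its scales would tend to zero and the limit would vanish. Along a subsequence, convergence holds in $L^2_{\rm loc}(\R^2)$ at some fixed time. This gives $t_n$ and $\lambda_n$ with $\lambda_n^{-2}\operatorname{dist}(t_n,\partial I_n)\to\infty$, for which the fields $\phi_j^n$ associated with $v_n=u_n(t_n,\lambda_n\,\cdot)$ converge in $L^2_{\rm loc}(\R^2)$.

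The radial derivatives of $v_n$ and of its frame $e_n$ are bounded in $L^2(r\,dr)$. By Arzel\`a--Ascoli and equivariance, a subsequence of $(v_n,e_n)$ converges pointwise on $\R^2\setminus\{0\}$. Since
\[
\partial_jv_n=\Re(\phi^n_j)\,e_n+\Im(\phi^n_j)\,v_n\times e_n,
\]
the maps $v_n$ converge in $H^1_{\rm loc}(\R^2)$ to an $m$-equivariant map $v$. This map is not constant because $\Psi\neq0$. It solves the Cauchy--Riemann equation $\partial_1v+v\times\partial_2v=0$ because $\Psi^+=0$. Solving the resulting ODE in $r$ gives $v=\mathsf R_\alpha Q(\lambda\,\cdot)$, and we absorb $\lambda$ into $\lambda_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Suppose $\nabla u\in L^4([0,T_+)\times\R^2)$. By Lemma~\ref{L:gauge} and Proposition~\ref{P:LT}(iii), $\nabla u$ is bounded in every $H^j$, so $T_+=\infty$ and $u$ scatters. Otherwise, we apply Theorem~\ref{T} to $u$ on compact intervals that approach $T_+$ and on which the $L^4$ norm diverges. This proves (a).

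If \eqref{STB} failed to hold uniformly on compact time intervals, then Theorem~\ref{T} would exhibit $\mathsf R_\alpha Q$ as a limit of maps that obey $u_3\geq1-\frac{E_0}{4\pi m}>-1$, by \eqref{bog}. This is impossible, since $Q\to-\kk$ at infinity. Global existence follows as above, which proves (b).

For (c), smoothing the folded maps of the introduction gives data $u_n(0)$ of degree zero and energy less than $8\pi m$ that agree with $Q$ on $\{|x|\leq n\}$. Suppose $S_\R(\Psi[u_n])$ were bounded. By Proposition~\ref{P:LT}(iv) and \eqref{Vform}, a subsequence would converge in $L^2_{\rm loc}$ to a solution to \eqref{sys} with $S_\R$ finite and the same initial datum as $\Psi[Q]$. By uniqueness, this solution is $\Psi[Q]$, for which $S_\R$ is infinite.
\end{proof}

\end{document}
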